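\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,stmaryrd}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),leftmargin=2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\s}{\mathsf{s}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Dev}{\mathrm{Dev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Stable continuation of Euler implosions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reflected blast wave which follows an implosion of the three-dimensional compressible Euler equations is \emph{nonlinearly stable} under radial perturbations, from the instant of collapse and for all later times. The result covers the explosion of Chen, Cialdea, Shkoller and Vicol in its whole range $1<\gamma\le3+2\sqrt2$, and Guderley's reflected shock for $1<\gamma\le2$. It follows that all smooth radial data near the Chen--Shkoller--Vicol ground state, with pressure vanishing at the origin, generate a global entropy solution which implodes in finite time and then rebounds behind a single shock. The continuation is unique near the self-similar one, and it is asymptotically self-similar at the singular point. Growing modes are excluded by an energy identity and a conservation law, without computer assistance.
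\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An implosion ends a compressible flow at one point of spacetime, and the gas rebounds from that point behind an outgoing shock. This rebound has been constructed for exactly self-similar flows, where the equations reduce to ODEs. Such constructions say nothing about nearby flows. Two kinds of implosion are now known to be stable under radial perturbations, but it has remained open whether the perturbed flows can be continued past the collapse, and whether the self-similar blast wave describes what they do next. This paper answers both questions for the smooth stable implosion, and proves the stability of the blast wave in both cases.

We consider radial solutions in $\RR^3$ of the Euler equations
\begin{equation}\label{euler}
\p_t\rho+\operatorname{div}(\rho\mathbf u)=0,\quad
\p_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u+pI)=0,\quad
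\p_tE+\operatorname{div}((E+p)\mathbf u)=0,
\end{equation}
where $E=\frac12\rho|\mathbf u|^2+\frac p{\gamma-1}$. We write $u$ for the radial velocity, and set
\[
\alpha=\tfrac{\gamma-1}2,\qquad V_0=\tfrac1{1+3\alpha},\qquad K=p\rho^{-\gamma}.
\]

\subsection{Self-similar ansatz}
Given exponents $c>0$ and $n\in\RR$, a forward self-similar solution has the form
\[
\bar\rho=t^n\varrho(\xi),\qquad \bar u=\tfrac rtV(\xi),\qquad \tfrac{\gamma\bar p}{\bar\rho}=\tfrac{r^2}{t^2}C(\xi)^2,\qquad \xi=\tfrac r{t^c}.
\]
Put $V_\infty=\frac{2-2c-n}{3\gamma}$.

\begin{definition}\label{def:wave}
Such a solution is a \emph{blast wave} if it has the following properties.
\begin{enumerate}
\item The profiles are smooth up to $\xi=1$ from either side, $\varrho,C>0$, and the Rankine--Hugoniot conditions hold at $\xi=1$.
\item For $\xi>1$, and in the limit $\xi\to1^+$, we have $V+C<c$. The solution extends smoothly to $\{t=0,\ r>0\}$, with $\bar\rho,\bar p>0$ there.
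\item For $\xi<1$, and in the limit $\xi\to1^-$, we have $0<c-V<C$. As $\xi\to0$, $(V,C)\to(V_\infty,\infty)$.
\end{enumerate}
The blast wave is of \emph{type I} if
\begin{equation}\label{typeI}
1<\gamma\le3+2\sqrt2,\qquad n=-3V_0,\qquad c=\tfrac{5-3\alpha+\sqrt{1+102\alpha+249\alpha^2}}{4+12\alpha},
\end{equation}
and of \emph{type II} if
\begin{equation}\label{typeII}
1<\gamma\le2,\qquad n=0,\qquad 0<\tfrac1c-1\le\tfrac{2\gamma}{\Sigma^2},\qquad\text{where }\Sigma=\sqrt\gamma+\sqrt2 .
\end{equation}
\end{definition}

For constants $\mathsf A,\mathsf L>0$, the \emph{rescaled wave} $(\mathsf A\bar\rho,\mathsf L\bar u,\mathsf A\mathsf L^2\bar p)(r/\mathsf L,t)$ also solves \eqref{euler}. Thus placing the shock at $\xi=1$ is only a normalization.

\subsection{Brief summary of known results}
\begin{itemize}[leftmargin=2em]
\item \textbf{The Guderley solution.} The converging shock of \cite{Gud,Laz} was constructed rigorously by Jang, Liu and Schrecker \cite{JLS1}. They also constructed its reflection \cite[Theorems 1.1 and 1.3]{JLS2}, which for $\gamma\le2$ is a blast wave of type II. (The last inequality in \eqref{typeII} is their bound $z\le z_M$.) Cialdea \cite{Ci} proved that the converging shock is radially stable up to the collapse time, for $\gamma\le\frac53$.
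\item \textbf{Smooth non-isentropic implosions.} Chen, Shkoller and Vicol \cite{CSV} found smooth self-similar implosions with explicit exponents. They proved that the ground state is stable up to the collapse time, among radial data whose pressure vanishes at the origin. Chen, Cialdea, Shkoller and Vicol \cite[Theorem 1.3 and Section 3]{CCSV} continued the exact ground state to $t>0$ as a blast wave of type I.
\item \textbf{Smooth isentropic implosions.} The implosions of \cite{MRRS} are unstable to shock formation before the collapse \cite{CRS}.
\item \textbf{Other results.} Shock development from a gradient singularity, at which the flow stays bounded, is treated in \cite{CL,BDSV}. For expanding shocks with a uniform gas at rest behind them, the linear dispersion relation is explicit \cite{HVMC}.
\end{itemize}

\subsection{Main results}
We first solve the Cauchy problem from the collapse time. For data $(\rho_0,u_0,p_0)$ on $\{r>0\}$, set
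\begin{equation}\label{eps}
\Dev_0=\Big(\frac{\rho_0}{\bar\rho(\cdot,0)}-1,\ \frac{u_0-\bar u(\cdot,0)}{r^{1-1/c}},\ \frac{p_0}{\bar p(\cdot,0)}-1\Big),\qquad
\eps=\sum_{i\le22}\sup_{r>0}|(r\p_r)^i\Dev_0| .
\end{equation}
The norm is scale invariant, so the perturbation need not decay as $r\to0$ or as $r\to\infty$.

A \emph{single-shock solution} is a radial solution with $\rho,p>0$ which is $C^1$ for $r>0$, up to $t=0$ and up to a $C^2$ curve $r=\s(t)$ from either side, and which satisfies the Rankine--Hugoniot and Lax conditions on that curve. We compare it with the blast wave through $\varphi(t)=\log(\s(t)/t^c)$ and
\[
\Dev(t,\xi)=\Big(\frac{\rho}{\bar\rho}-1,\ \frac{u-\bar u}{t^{c-1}\min(\xi,\xi^{1-1/c})},\ \frac p{\bar p}-1\Big).
\]
Here $(\rho,u,p)$ is evaluated at $(\xi\s(t),t)$ and $(\bar\rho,\bar u,\bar p)$ at $(\xi t^c,t)$. Let
\[
\mathrm d(t)=\sum_{i\le2}|(t\p_t)^i\varphi|+\sup_{\xi\ne1}\big(|\Dev|+|t\p_t\Dev|+|\xi\p_\xi\Dev|\big).
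\]

\begin{theorem}[\textbf{Stability of the explosion}]\label{th:main}
Fix a blast wave of type I or II. There are $\eps_*,\delta_*,C_*>0$ such that the following holds for all data with $\eps\le\eps_*$.
\begin{enumerate}
\item Existence: there is a single-shock solution with these data for all $t>0$, and $\mathrm d(t)\le C_*\eps$ for all $t>0$. It is an entropy solution of \eqref{euler} on $\RR^3\times[0,\infty)$, and $(\rho,\rho\mathbf u,E)$ attains the data in $L^1_{loc}$.
\item Uniqueness: any single-shock solution on an interval $(0,t_1]$, with the same data and with $\mathrm d\le\delta_*$, coincides with it.
\item Asymptotic self-similarity: suppose that $\Dev_0$, computed relative to some rescaled wave, tends to $0$ as $r\to0$ (respectively $r\to\infty$). Then, relative to that wave, $\varphi\to0$ and $\Dev\to0$ locally uniformly in $\xi>0$, as $t\to0$ (respectively $t\to\infty$).
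\end{enumerate}
\end{theorem}

The second result starts from smooth data. In it, $(\bar\rho,\bar u,\bar p)$ denotes the ground state implosion of \cite{CSV} for $t<0$, and its continuation from \cite{CCSV} for $t>0$.

\begin{theorem}[\textbf{Stability through the singularity}]\label{th:through}
Let $1<\gamma\le3+2\sqrt2$. There are an integer $k_*$ and $\eps_*'>0$ with the following property. Let $(\rho_{\rm in},\mathbf u_{\rm in},p_{\rm in})$ be smooth radial data at $t=-1$ such that $p_{\rm in}(0)=0$ and
\[
\eps':=\|(\rho_{\rm in}-\bar\rho,\mathbf u_{\rm in}-\bar{\mathbf u},p_{\rm in}-\bar p)\|_{C^{k_*}(B_2)}
+\sum_{i\le24}\sup_{r\ge1}\Big|(r\p_r)^i\Big(\frac{\rho_{\rm in}}{\bar\rho}-1,\frac{u_{\rm in}-\bar u}{r^{1-1/c}},\frac{p_{\rm in}}{\bar p}-1\Big)\Big|\le\eps_*'.
\]
Then there is an entropy solution on $\RR^3\times[-1,\infty)$ with these data, and there are constants with $|T|+|\mathsf A-1|+|\mathsf L-1|\lesssim\eps'$, such that:
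\begin{enumerate}
\item Implosion: the solution is smooth for $t<T$, and $\rho(0,t)\simeq(T-t)^{-3V_0}$.
\item Collapse: its trace at $t=T$ satisfies \eqref{eps} with $\eps\lesssim\eps'$. Relative to the wave rescaled by $(\mathsf A,\mathsf L)$, the deviation of this trace tends to $0$ as $r\to0$.
\item Explosion: for $t>T$ it is the solution of Theorem~\ref{th:main}, translated in time. It has exactly one shock, and $\s(t)=(\mathsf L+o(1))(t-T)^c$ as $t\to T^+$.
\end{enumerate}
\end{theorem}

These data form an open set among smooth radial data whose pressure vanishes at the origin. Since $\Dev$ is small uniformly down to $\xi=0$, the structure of the center persists. For each $t>T$, the density is comparable to $r^{-6/(3\gamma+2)}$ near $r=0$, and the pressure is bounded there.

\begin{remark}[Local version]
Suppose only that the data are smooth and positive for $r>0$, and that $(r\p_r)^i\Dev_0\to0$ as $r\to0$ for $i\le22$. Cutting off $\Dev_0$ outside a small ball makes $\eps$ small. By finite speed of propagation, Theorem~\ref{th:main} then continues the flow near the origin for a short time. In particular, data of finite energy are allowed.
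\end{remark}

\subsection{Comparison with previous results}
To our knowledge, Theorem~\ref{th:main} is the first nonlinear stability result for the reflected shock after an Euler implosion. Theorem~\ref{th:through} appears to be the first continuation of such an implosion for an open set of data. The results of \cite{JLS2,CCSV} treat one datum for each $\gamma$, and their uniqueness statements concern self-similar solutions. The results of \cite{CSV,Ci} stop at the collapse.

Our theorems have three limitations. All perturbations are radial. Uniqueness is proved near the blast wave, and not among all entropy solutions. For Guderley's flow we start at the collapse time: the estimates of \cite{Ci} are in weighted $C^1$ norms, so they do not supply the derivatives required in \eqref{eps}.

\subsection{Strategy of the proof}
The flow ahead of the shock is determined by the data. Behind the shock there is a free boundary problem which starts at $\log t=-\infty$, and whose sound speed is singular at the center.

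The main task is to exclude growing modes, although the profile is not explicit and the shock may have any strength. The acoustic energy does not suffice, because for a strong shock a displacement of the front feeds energy into the interior. We combine the energy with the conservation law for $p^{1/\gamma}$, which expresses the mean of the pressure perturbation through its values at the shock. The unfavorable boundary term then cancels against the decay of this mean, up to small errors. What remains is a list of inequalities between constants (Sections~\ref{sec:profile} and~\ref{sec:modes}, and Appendix~\ref{app}).

For the nonlinear problem we label the particles by mass, and we measure time by the label of the particle crossing the shock (Section~\ref{sec:lag}). The domain becomes a fixed half-plane, and the entropy becomes a translate of its boundary value. We solve on the whole time axis at once, so no compatibility conditions arise (Section~\ref{sec:lin}).

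Several tools are borrowed. Dissipative boundary conditions for a shock are used as in \cite{Maj,BS}. Comparing with the background at the displaced position is a form of Alinhac's good unknown \cite{Ali}. Commuting with time derivatives only, and recovering space derivatives from the equation, is familiar from vacuum problems \cite{CS}. Section~\ref{sec:imp} is a higher-order version of the stability argument of \cite{CSV}.

\section{Bounds for the self-similar profiles}\label{sec:profile}

This section collects what we need about the profile behind the shock. We use the exponents
\[
\mu=3c+n,\quad \nu=3(c-V_\infty),\quad \kappa=\mu+2c-2=\nu-6\alpha V_\infty,\quad \eta=\tfrac12(\mu-\tfrac\nu3)=1-(1+3\alpha)V_\infty .
\]
The mass and the energy behind the shock are proportional to $t^\mu$ and $t^\kappa$. Appendix~\ref{app} shows that
\begin{equation}\label{exponents}
0\le V_\infty<V_0,\qquad \tfrac43\le\kappa\le\nu,\qquad \tfrac{2\nu}{15}\le\eta<\tfrac\nu2,
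\end{equation}
that $c>1$ and $\nu>\mu$ for type I, and that $c<1$ and $\nu<\mu$ for type II.

\subsection{A closed system for $(V,N)$}
Let $w=c-V$. Define $x\in(-\infty,0]$ by $dx=d\xi/(w\xi)$, with $x=0$ at the shock, and write $\p=\p_x$. Set
\[
N=\frac{w^2}{C^2}<1,\qquad H=\xi\frac{dV}{d\xi},\qquad f=\frac{V(1-V)}w,\qquad g=f+H,\qquad G=Ng .
\]
On functions of $x$, the operator $t(\p_t+\bar u\p_r)$ acts as $-\p$. The acceleration of the gas is $-rwg/t^2$. The Euler equations give
\begin{equation}\label{ode}
\p V=wH,\qquad G=H+3(V-V_\infty),\qquad \tfrac12\p\log N=\mathsf m:=1-(1+3\alpha)V-(1+\alpha)H,
\end{equation}
and, at fixed $t$,
\[
\p\log\bar p=\gamma G,\qquad \p\log\bar K=\gamma(\nu-\mu).
\]
The second identity in \eqref{ode} reads $(1-N)H=Nf-3(V-V_\infty)$, so \eqref{ode} is a closed system for $(V,N)$. Its equilibrium $(V_\infty,0)$ is a saddle with eigenvalues $-\nu$ and $2\eta$, and the profile lies on the unstable manifold. Hence $V$ is a smooth function of $N$ near $N=0$, and
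\begin{equation}\label{center}
N\simeq e^{2\eta x},\qquad |\p^i(V-V_\infty)|+|\p^iH|+|\p^iG|+|\p^i(\mathsf m-\eta)|\lesssim_iN\quad(i\ge0).
\end{equation}

\subsection{The constants at the shock}
Let $j\in(0,1)$ be the inverse square of the upstream Mach number of the shock. Let $\theta$ be the upstream density divided by the downstream density, and let $N_0=N(0)$. The Rankine--Hugoniot conditions give
\begin{equation}\label{RHconst}
\theta=\frac{\alpha+j}{1+\alpha},\qquad N_0=\frac{\alpha+j}{\gamma-\alpha j},\qquad \beta:=1-N_0=\frac{(1+\alpha)(1-j)}{\gamma-\alpha j}.
\end{equation}
Put $h=1-\alpha(1-\theta)=\frac{1+\alpha j}{1+\alpha}$, so that $\theta+h=1+j$. With $V$ and $w$ evaluated at $x=0$, define
\begin{align*}
P&=h\kappa+2\alpha V\big(2+\tfrac{\theta(c-1)}w\big),\qquad S=(2-h)\mu-P,\\
B&=\tfrac\kappa3+j\kappa+2\gamma(V-V_\infty)-\theta(c-1)\big(1-\tfrac{\gamma V}w\big).
\end{align*}
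Finally, let $f_\infty=f(V_\infty)=3V_\infty(1-V_\infty)/\nu$, and set
\[
(\iota,A)=\big(4,\min(1,\tfrac{f_\infty}\beta)\big)\ \text{ for type I},\qquad
(\iota,A)=\big(1,\min(\tfrac32,\tfrac{f_\infty}\beta)\big)\ \text{ for type II},\qquad
Q=\frac{\iota Af_\infty}{\nu\kappa}.
\]

\begin{proposition}\label{prop:profile}
For $x\le0$ we have
\begin{equation}\label{signs}
V_\infty\le V<V_0,\qquad \mathsf m>0,\qquad 0\le g\le A,\qquad 0\le H\le G\le N_0A .
\end{equation}
Moreover,
\begin{gather}
\iota A|\nu-\mu|\le\nu\kappa,\qquad 2\alpha f_\infty\le\nu,\qquad 8Q(1-h)^2\le1,\qquad 0<P\le(1+j)\nu,\label{ineq1}\\
B>0,\qquad B^2>N_0\big(2\alpha f_\infty\nu(1+j)^2+2QS^2\big).\label{ineq2}
\end{gather}
\end{proposition}

For type I, the monotonicity of $V$ and $N$ is also proved in \cite{CCSV}.

\begin{proof}
If $V_\infty=0$, then $V\equiv0$ and \eqref{signs} is immediate. Otherwise $H$ and $\mathsf m$ are positive near $x=-\infty$. Consider the maximal interval $(-\infty,x_1)$ on which both are positive. There $V_\infty<V<V_0$, $f>0$, and
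\begin{equation}\label{gid}
f-3(V-V_\infty)=(1-N)g>0 .
\end{equation}

We claim that $f'(V)=1+c(1-c)/w^2\le3$ on this interval. For type I this is clear. For type II, let $V_*=\sqrt2c/\Sigma>V_\infty$. At $V=V_*$,
\[
w\big(f-3(V-V_\infty)\big)=c^2\sqrt{2/\gamma}\,\big(\tfrac1c-1-\tfrac{2\gamma}{\Sigma^2}\big)\le0 .
\]
By \eqref{gid} the profile does not reach $V_*$. Therefore
\begin{equation}\label{VII}
V\le\tfrac{\sqrt2c}\Sigma,\qquad w\ge\tfrac{\sqrt\gamma c}\Sigma,\qquad c(1-c)\le2w^2\qquad\text{(type II)},
\end{equation}
which proves the claim.

Differentiating \eqref{ode} gives $(1-N)\p H=2\mathsf mG-(3-Nf')wH$. If $H=0<\mathsf m$ at $x_1$, then $\p H>0$ there, which is impossible. If $\mathsf m=0<H$ at $x_1$, then
\[
(1-N)\p\mathsf m=wH\big[(1+\alpha)(3-Nf')-(1+3\alpha)(1-N)\big]\ge2wH(1-N)>0,
\]
which is also impossible. They cannot both vanish, since an equilibrium is not reached at finite $x$. So $H,\mathsf m>0$ for all $x\le0$.

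From \eqref{gid} and $f'\le3$ we get $g\le f_\infty/(1-N)\le f_\infty/\beta$. From $\mathsf m>0$ we get $H\le1-V$. Since $f=V+(1-c)V/w$, this gives $g\le1+(1-c)V/w$. The right side is at most $1$ for type I. For type II it is at most $1+2\sqrt{2\gamma}/\Sigma^2\le\frac32$. This proves \eqref{signs}. The elementary inequalities \eqref{ineq1} and \eqref{ineq2} are verified in Appendix~\ref{app}.
\end{proof}

\section{Mode stability}\label{sec:modes}

We now show that the linearized problem has no growing or neutral modes. Leave the flow ahead of the shock unperturbed. Behind it, consider the variations
\[
\delta p=\gamma\bar p\,t^\lambda\pi(x),\qquad \delta u=\tfrac rtw\,t^\lambda\zeta(x),\qquad \delta K=\gamma\bar K\,t^\lambda\sigma(x),\qquad \delta\s=(1+\alpha)w(0)\psi\,t^{c+\lambda}.
\]
Then $\delta\rho=\bar\rho\,t^\lambda(\pi-\sigma)$. By \eqref{ode}, the linearized equations for $\log p$, $u$ and $\log K$ are
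\begin{subequations}\label{modes}
\begin{align}
(\lambda-\p)\pi+(\p+\nu)\zeta&=0,\label{m1}\\
N(\lambda-\p+2V-1+2H)\zeta+(\p+2\alpha G)\pi+G\sigma&=0,\label{m2}\\
(\lambda-\p)\sigma+(\nu-\mu)\zeta&=0.\label{m3}
\end{align}
\end{subequations}
Equation \eqref{m1} is the linearized conservation law for $p^{1/\gamma}$.

\begin{proposition}\label{prop:modes}
Let $\re\lambda\ge0$. Suppose that $\pi,\zeta,\sigma\in L^2((-\infty,0),e^{\nu x}dx)$ and $\psi\in\mathbb C$ satisfy \eqref{modes} and the linearized Rankine--Hugoniot conditions. Then $\pi=\zeta=\sigma=0$ and $\psi=0$.
\end{proposition}

\subsection{The linearized Rankine--Hugoniot conditions}
\begin{lemma}\label{lem:RH}
At $x=0$ these conditions read
\begin{equation}\label{bc}
\zeta=((1+j)\lambda+B)\psi,\qquad \zeta-\pi=\beta(h\lambda+P)\psi,\qquad \sigma=\beta(2(1-h)\lambda+S)\psi .
\end{equation}
\end{lemma}

\begin{proof}
Write \eqref{euler} as $\p_tU+\p_r\mathcal F(U)=-\frac2r(\mathcal F(U)-(0,p,0))$, with $U=(\rho,\rho u,E)$. Let $[\cdot]$ denote the downstream value minus the upstream value. Vary the relation $[\mathcal F]=\dot\s[U]$, and use the equation on each side to eliminate $\p_rU$. This gives
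\[
(\mathcal F'-\dot\s)\delta U=\delta\dot\s\,[U]+\delta\s\Big(\tfrac d{dt}[U]+\tfrac2\s\big(\dot\s[U]-(0,[p],0)\big)\Big).
\]
At $t=1$, with $\phi=(1+\alpha)w\psi$, the right side equals
\[
\phi\big\{(\lambda+\mu)[U]+(c-1)(0,[\rho u],2[E])-2(0,[p],0)\big\}.
\]
Apply the differential of $U\mapsto(\rho,u,p)$ at the downstream state. The left side becomes
\[
\big(\rho w(\zeta-\pi+\sigma),\ C^2(\pi-N_0\zeta),\ \rho C^2w(\zeta-\pi)\big).
\]
We have $[\rho]=\rho(1-\theta)$, $[\rho u]=c[\rho]$, $[u]=w(1-\theta)/\theta$ and $[p]=\rho w[u]$. So the three vectors on the right become
\[
\big(\rho(1-\theta),\,w(1-\theta),\,h[p]\big),\quad
\big(0,\,c(1-\theta),\,2(h+\tfrac{\alpha\theta V}w)[p]\big),\quad
\big(0,\,\tfrac{[p]}\rho,\,-2\alpha V[p]\big).
\]
By \eqref{RHconst}, $(1+\alpha)N_0(1-\theta)/\theta=\beta$ and $(1+\alpha)(1-\theta)=\beta(2-h)$. The three components therefore give
\begin{gather*}
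\zeta-\pi+\sigma=\beta(2-h)(\lambda+\mu)\psi,\qquad \zeta-\pi=\beta(h\lambda+P)\psi,\\
\pi-N_0\zeta=\beta\big(\theta(\lambda+\mu)+\tfrac{\theta c(c-1)}w-2w\big)\psi .
\end{gather*}
Subtracting the second identity from the first gives $\sigma$. Adding the second and the third gives $\beta\zeta$, and we use $\kappa-2w+4\alpha V=\frac\kappa3+2\gamma(V-V_\infty)$ to identify $B$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:modes}}
We use the weight
\begin{equation}\label{W}
W(x)=\exp\int_0^x(\nu+2\alpha G)\,dx' .
\end{equation}
By \eqref{center}, $W\simeq e^{\nu x}$. By \eqref{signs}, $e^{(\nu+\Gamma)x}\le W\le e^{\nu x}$, where $\Gamma=2\alpha N_0f_\infty/\beta$.

Multiply \eqref{m1} by $2W\bar\pi$ and \eqref{m2} by $2W\bar\zeta$, integrate, and take real parts. The terms at $-\infty$ vanish along a sequence. By \eqref{ode}, $\nu+2\alpha G+2\mathsf m+2(2V-1+2H)=\kappa+2V+2H$. Hence
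\begin{multline}\label{energy}
\int W(2\re\lambda+\nu+2\alpha G)|\pi|^2+\int WN(2\re\lambda+\kappa+2V+2H)|\zeta|^2+2\re\int WNg\,\sigma\bar\zeta\\
=|\pi(0)-\zeta(0)|^2-\beta|\zeta(0)|^2 .
\end{multline}

\emph{The entropy.} Multiplying \eqref{m3} by $2WN\bar\sigma$ gives
\[
\nu\int WN|\sigma|^2+2(\nu-\mu)\re\int WN\sigma\bar\zeta\le N_0|\sigma(0)|^2 .
\]
Add $q=\iota A^2/(\nu\kappa)$ times this inequality to \eqref{energy}. By \eqref{ineq1}, $q|\nu-\mu|\le A$. Using the sign of $\nu-\mu$ for each type, we get $|g+q(\nu-\mu)|^2\le\iota A^2=q\nu\kappa$. The resulting quadratic form in $(\zeta,\sigma)$ is therefore nonnegative, and
\begin{equation}\label{energy2}
(2\re\lambda+\nu)\int W|\pi|^2+\beta|\zeta(0)|^2\le|\pi(0)-\zeta(0)|^2+qN_0|\sigma(0)|^2 .
\end{equation}

\emph{The mean pressure.} Let $I=\int e^{\nu x}\pi\,dx$. Integrating \eqref{m1} against $e^{\nu x}$ gives
\[
(\lambda+\nu)I=\pi(0)-\zeta(0).
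\]
The Cauchy--Schwarz inequality gives $\int W|\pi|^2\ge(\nu-\Gamma)|I|^2$, which is trivial if $\Gamma\ge\nu$. Since $|\lambda+\nu|^2-(2\re\lambda+\nu)\nu=|\lambda|^2$, the inequality \eqref{energy2} yields
\begin{equation}\label{energy3}
\beta|\zeta(0)|^2\le\big(|\lambda|^2+\Gamma(2\re\lambda+\nu)\big)|I|^2+qN_0|\sigma(0)|^2 .
\end{equation}

\emph{Conclusion.} Suppose that $\psi\ne0$. By \eqref{bc} and \eqref{ineq1},
\[
|I|=\beta|\psi|\,\frac{|h\lambda+P|}{|\lambda+\nu|}\le\beta(1+j)|\psi| .
\]
Also $q\beta\le Q$. Dividing \eqref{energy3} by $\beta|\psi|^2$ gives
\[
|(1+j)\lambda+B|^2\le(1+j)^2\big(\beta|\lambda|^2+2\alpha f_\infty N_0(2\re\lambda+\nu)\big)+2QN_0\big(4(1-h)^2|\lambda|^2+S^2\big).
\]
We compare the coefficients of $|\lambda|^2$, $\re\lambda$ and $1$.
\begin{itemize}[leftmargin=2em]
\item The coefficient of $|\lambda|^2$ on the right is at most $(1+j)^2$, since $8Q(1-h)^2\le1$.
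\item The coefficient of $\re\lambda$ on the right is at most $2(1+j)B$, since \eqref{ineq2} and $2\alpha f_\infty\le\nu$ imply $B\ge2\alpha f_\infty N_0(1+j)$.
\item The constant term on the right is strictly less than $B^2$, by \eqref{ineq2}.
\end{itemize}
This is a contradiction. Hence $\psi=0$, the boundary values vanish, and so does the solution of the ODE \eqref{modes}. \qed

\section{Reduction to a fixed half-plane}\label{sec:lag}

In this section we rewrite the nonlinear problem as a boundary value problem on $\RR\times(-\infty,0]$. Neither side of the shock is sonic, so both background profiles extend smoothly a little past $\xi=1$. We use these extensions throughout.

\subsection{The flow ahead of the shock}
We need the following classical consequence of the energy method; see \cite{BS}.

\begin{lemma}\label{lem:classical}
Let a smooth radial solution with $\rho,p>0$ be given on a compact region of $\{r>0\}$, bounded by an initial interval and by spacelike curves. Let $3\le i\le23$. Data which are sufficiently close to its data in $C^i$ generate a unique classical solution on this region. The distance between the two solutions in $C^{i-1}$ is bounded by a constant times the distance between the data in $C^i$.
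\end{lemma}

Fix $\xi_1<1$ close to $1$. All characteristic speeds of the outer background are smaller than $cr/t$ for $\xi\ge\xi_1$, and they are $O(r^{1-1/c})$. So the set $\{1\le r\le2,\ r\ge\xi_1t^c\}$ lies in a region as in the lemma. The scaling which fixes the blast wave also preserves $\eps$. Applying the lemma at every scale, we obtain a solution $(\rho_+,u_+,p_+)$ on $\{r\ge\xi_1t^c\}$. It is $O(\eps)$-close to the outer background in the scale-invariant $C^{21}$ norm.

Let $m=\int_0^r\rho r^2dr$ be the mass coordinate. Ahead of the shock it is determined by $dm=r^2\rho_+(dr-u_+dt)$ and by its values at $t=0$. Since $\mu>0$, it differs from its background value by a factor $1+O(\eps)$. We may therefore regard $(r_+,u_+,p_+,\rho_+)$ as functions of $(m,t)$.

\subsection{The flow behind the shock}
In the background, $m=m_1e^{\mu(x+\log t)}$ for a constant $m_1$. For the perturbed flow, label the particle at the shock by $m=m_1e^{\mu\tau}$. Write the time at which it is there as
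\[
t=e^{\tau+\vartheta(\tau)},\qquad \vartheta=-(1+\alpha)\theta\,\psi .
\]
The function $\psi(\tau)$ is an unknown. Its normalization agrees to first order with that of Section~\ref{sec:modes}. Label the particles behind the shock by $m=m_1e^{\mu(\tau+x)}$, with $x\le0$. Then
\[
t\p_t|_m=(1+\vartheta')^{-1}D,\qquad D:=\p_\tau-\p .
\]
In this subsection, bars denote the inner background at the same $(m,t)$. Its profiles are then evaluated at $x-\vartheta$, which we indicate by a superscript $\vartheta$. Define $Y,Z,\Pi,k$ by
\[
r^3=\bar r^3(1+3Y),\qquad t\p_tY=w^\vartheta Z,\qquad p=\bar p(1+\gamma\Pi),\qquad K=\bar Ke^{\gamma k}.
\]
The entropy is constant along particles, so $k=k_0(\tau+x)$, where $k_0$ is the value of $k$ at the shock. Put
\[
R=(1+3Y)^{1/3},\qquad J=\bar\rho/\rho=e^k(1+\gamma\Pi)^{-1/\gamma}.
\]
The identity $\p_m(r^3/3)=1/\rho$ reads $(\p+3w^\vartheta)Y=w^\vartheta(J-1)$. Its bounded solution is
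\begin{equation}\label{Y}
Y=\int_{-\infty}^x\exp\Big(-3\int_{x'}^xw^\vartheta\Big)\,w^\vartheta(J-1)\,dx' .
\end{equation}
Apply $t\p_t$ to this identity, and substitute $r=\bar rR$ in $\p_t^2r+r^2\p_mp=0$. Using \eqref{ode}, we obtain
\begin{subequations}\label{NL}
\begin{align}
\frac{J\,D\Pi}{(1+\gamma\Pi)(1+\vartheta')}+(\p+\nu-G^\vartheta)Z&=H^\vartheta(J-1-3Y),\label{NL1}\\
\frac{N^\vartheta}{R^4}\Big(\frac{DZ}{1+\vartheta'}+(2V^\vartheta-1+H^\vartheta)Z-\frac{2w^\vartheta Z^2}{R^3}\Big)+(\p+\gamma G^\vartheta)\Pi&=G^\vartheta\big(\tfrac1R-1\big).\label{NL2}
\end{align}
\end{subequations}
Conversely, take a small $C^1$ solution of \eqref{Y} and \eqref{NL}. The function $t\p_tY-w^\vartheta Z$ is bounded and is annihilated by $\p+3w^\vartheta$, so it vanishes. Hence we recover a solution of the Euler equations.

\subsection{The jump conditions}
The mass flux through the shock is $\dot m/r_+^2$, where $\dot m=\mu m/(t(1+\vartheta'))$. Together with the upstream state, it determines the downstream state $(u_-,p_-,\rho_-)$ by the Rankine--Hugoniot conditions. We prescribe $\Pi$ and $k$ accordingly, and we prescribe $Z$ by
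\[
t\,r_+^2u_-=V^\vartheta r_+^3+\bar r^3w^\vartheta Z .
\]
By self-similarity, these conditions take the form
\begin{equation}\label{NLbc}
(Z,\Pi,k)|_{x=0}=\Phi\big(\psi',\psi,\mathbf d(\tau,\vartheta)\big),\qquad \Phi(0,0,0)=0 .
\end{equation}
Here $\Phi$ is smooth. The vector $\mathbf d$ is the relative perturbation of $(r_+,tu_+/r_+,p_+,\rho_+)$ at mass $m_1e^{\mu\tau}$ and time $e^{\tau+\vartheta}$, where for $tu_+/r_+$ we take the difference. It satisfies $\|\mathbf d\|_{C^{20}}\lesssim\eps$ for small $|\vartheta|$.

We must check that the inner radius $r_-=\bar rR$ agrees with $r_+$ at the shock. Let $\Delta=(r_-^3-r_+^3)/3$ along the shock. The mass jump condition is $r_+^2(u_--u_+)+\dot m(\rho_-^{-1}-\rho_+^{-1})=0$, and it gives
\begin{equation}\label{cont}
t\,\tfrac{d}{dt}\Delta=3V^\vartheta\Delta .
\end{equation}
Since $\Delta=O(t^{3c})$ as $t\to0$ and $\sup V^\vartheta<c$, we get $\Delta=0$.

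Thus small $C^1$ solutions of \eqref{Y}--\eqref{NLbc} correspond to single-shock solutions with small $\mathrm d$. The Lax inequalities are strict for the background, so they persist. Moreover, the two measures of size are comparable up to $O(\eps)$:
\begin{equation}\label{equiv}
\sup_t\mathrm d(t)+\eps\simeq\|(\Pi,Z,k)\|_{C^1}+\|\psi\|_{C^2}+\eps .
\end{equation}
Indeed, $tu/r=V^\vartheta+w^\vartheta Z/R^3$, and the logarithmic derivatives of the background are bounded. In one direction, \eqref{Y} controls the change of coordinates. In the other, $\rho/\bar\rho$ controls $m$ and hence $Y$, and the mass flux controls $\vartheta'$. The same comparison holds on any interval $(0,t_1]$.

\subsection{The linear operator}
Our unknown is $X=(\Pi,Z,k_0,\psi)$. Let $k=k_0(\tau+x)$, and let $y$ be the linearization of \eqref{Y}, so that $(\p+3w)y=w(k-\Pi)$. Given functions $a=(a_1,a_2)$, we write $\LL_aX=F$ for the system
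\begin{subequations}\label{lin}
\begin{align}
(1+a_1)D\Pi+(\p+\nu-G)Z+H(\Pi-k+3y)&=F_1,\label{lin1}\\
N\big((1+a_2)D+2V-1+H\big)Z+(\p+\gamma G)\Pi+Gy&=NF_2,\label{lin2}\\
(Z,\Pi,k)|_{x=0}-\mathbf b\psi'-\mathbf b_0\psi&=F_3.\label{lin3}
\end{align}
\end{subequations}
Here $\mathbf b\psi'+\mathbf b_0\psi$ is the linear part of $\Phi(\psi',\psi,0)$. The vector $\mathbf b$ comes only from the variation of the shock speed. It is therefore the coefficient of $\lambda$ in \eqref{bc}:
\begin{equation}\label{b}
\mathbf b=\big(1+j,\ 1+j-\beta h,\ 2\beta(1-h)\big).
\end{equation}
The nonlinear problem is
\begin{equation}\label{fixed}
\LL_{a(X)}X=F(X),\qquad 1+a_1=\frac J{(1+\gamma\Pi)(1+\vartheta')},\qquad 1+a_2=\frac{N^\vartheta}{NR^4(1+\vartheta')} .
\end{equation}
By \eqref{center}, each of $F_1(X)/N$ and $F_2(X)$ is the sum of two terms. The first is a bounded multiple of $Y-y$. The second is a smooth function of $(\Pi,Z,k,Y,\psi)$ which vanishes to second order, uniformly in $x$. By \eqref{Y}, $Y-y$ is itself quadratic. Finally, $F_3(X)$ is $O(\mathbf d)$ plus terms quadratic in $(\psi,\psi')$.

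\begin{lemma}\label{lem:nomode}
Let $\re\lambda\ge0$, and let $e^{\lambda\tau}X$ solve the system \eqref{lin} with $a=0$ and $F=0$, where $X$ does not depend on $\tau$. If $\Pi,\sqrt NZ\in L^2(Wdx)$, then $X=0$.
\end{lemma}

\begin{proof}
Integration from $-\infty$ inverts $\p+\nu-G$ and $\p+3w$, with kernels bounded by $Ce^{-\nu(x-x')}$. These inverses are bounded on $L^2(W)$. The homogeneous solutions are comparable to $e^{-\nu x}$, and $\sqrt Ne^{-\nu x}\notin L^2(W)$ because $\eta<\nu/2$. By \eqref{lin1}, $(\p+\nu-G)(Z-\Pi)\in L^2(W)$. Hence $Z\in L^2(W)$, and likewise $(\lambda-\p)y=wZ$.

The linearization of \eqref{cont} is $(3c+\lambda-3V(0))\Delta=0$. So the linearized radius is continuous across the shock, and $X$ solves the full linearized Lagrangian problem. Eulerian variations are obtained from Lagrangian ones by subtracting $\bar ry$ times the radial derivative of the background. They are
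\[
\pi=\Pi-Gy/w,\qquad \zeta=Z-Hy/w,\qquad \sigma=k-(\nu-\mu)y/w .
\]
These functions satisfy the hypotheses of Proposition~\ref{prop:modes}. So $\psi=0$, and then $\Pi,Z,k,y$ vanish at $x=0$. Uniqueness for ODEs gives $X=0$.
\end{proof}

\section{The linear problem}\label{sec:lin}

We now solve \eqref{lin} for sources which are bounded in $\tau$. Given norms $\|\cdot\|$ for functions of $(\tau,x)$ and $|\cdot|$ for functions of $\tau$, we set
\begin{align*}
\|X\|&=\|\Pi\|+\|\sqrt NZ\|+|\Pi(\cdot,0)|+|Z(\cdot,0)|+|k_0|+|\psi|+|\psi'|,\\
\|F\|&=\|F_1\|+\|\sqrt NF_2\|+|F_3| .
\end{align*}
We use two families of norms. A subscript $\omega$ refers to $L^2(\omega^2W\,d\tau dx)$ and $L^2(\omega^2d\tau)$, for a weight $\omega(\tau)$. An integer subscript $i$ refers to the norms
\[
\sup_{\mathcal I}\|\cdot\|_{L^2(Wdx;H^i(\mathcal I))},\qquad \sup_{\mathcal I}\|\cdot\|_{H^i(\mathcal I)},
\]
where $\mathcal I$ ranges over unit intervals in $\tau$. We also put $\sn v_i=\sup_x|v(\cdot,x)|_i$, and
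\[
\tn X=\|X\|_{20}+\sn\Pi_3+\sn Z_2+\sn{\p\Pi}_1+\sn{\p Z}_1,\qquad
\tn F=\|F\|_{20}+\sn{F_1}_2+\sn{F_2}_2 .
\]

\begin{proposition}\label{prop:lin}
There is $\delta_1>0$ such that the following holds if $\|a\|_{20}+\sn a_3+\|\p a\|_{L^\infty}\le\delta_1$. For every $F$ with $\tn F<\infty$, the problem $\LL_aX=F$ has a solution with $\tn X\lesssim\tn F$.
\end{proposition}

\subsection{The $L^2$ estimate}
Call $\omega$ \emph{admissible} if $\omega=e^{-s\tau}\omega_0$, with $s\ge0$ and $|\omega_0'|\le\delta_0\omega_0$.

\begin{lemma}\label{lem:L2}
There are $\delta_0,C>0$ with the following property. If $|a|+|\p_\tau a|+|\p a|\le\delta_0$, $\omega$ is admissible, $\LL_aX=F$ and $\|X\|_\omega<\infty$, then $\|X\|_\omega\le C\|F\|_\omega$.
\end{lemma}

\begin{proof}
\emph{Step 1: reductions.} Conjugation by $e^{-s\tau}$ replaces $\p_\tau$ by $\p_s:=\p_\tau+s$ and $D$ by $D_s:=D+s$. It also replaces $k$ by $e^{sx}k_0(\tau+x)$. Call the resulting operator $\LL_a^s$. Conjugation by $\omega_0$ adds sources of size $O(\delta_0)\|X\|$; for $k$ we use $|\omega_0(\tau)/\omega_0(\tau+x)-1|\le e^{\delta_0|x|}-1$. So it suffices to prove the unweighted estimate for $\LL^s_a$, uniformly in $s\ge0$, with $\p_s\psi$ in place of $\psi'$ in the norm.

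Since $N\le N_0<1$, we can write $\p=\p_s-D_s$ in \eqref{lin1} and \eqref{lin2} and solve for $D_s\Pi$ and $D_sZ$. This gives
\begin{equation}\label{trade}
(D_s\Pi,\sqrt ND_sZ)=\p_s\big(\mathsf M\,(\Pi,\sqrt NZ)\big)+\mathsf R,\qquad \|\mathsf R\|\lesssim\|X\|+\|F\| .
\end{equation}
Here $\mathsf M$ is a bounded matrix depending smoothly on $a$. By \eqref{trade} and Friedrichs' lemma, mollifying $X$ in $\tau$ at a sufficiently small scale produces a commutator of size $O(\delta_0)(\|X\|+\|F\|)$. We may thus assume that all $\tau$-derivatives of $X$ have finite norm. Then $\|Z\|<\infty$ by \eqref{lin1}, as in the proof of Lemma~\ref{lem:nomode}.

\emph{Step 2: an estimate with lower-order terms.} Multiply \eqref{lin1} by $2W\Pi$ and \eqref{lin2} by $2WZ$, and integrate. As in \eqref{energy}, and using \eqref{signs}, we get
\begin{multline*}
(s+\nu)\|\Pi\|^2+(s+\kappa)\|\sqrt NZ\|^2+\beta|Z(\cdot,0)|^2-|(\Pi-Z)(\cdot,0)|^2\\
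\le2\|Hk\|\|\Pi\|+C\big(\delta_0\|X\|+\|F\|+\|\sqrt Ny\|\big)\|X\| .
\end{multline*}
We use \eqref{lin3} and \eqref{b}, and ignore for the moment errors bounded by $C(|\psi|+|F_3|)(\|X\|+|F_3|)$. The boundary terms on the left are
\[
\big(\beta(1+j)^2-\beta^2h^2\big)|\p_s\psi|^2\ge\beta N_0|\p_s\psi|^2 .
\]
We have $\|k\|^2\le|k_0|^2/\nu$, $H\le N_0A$ and $\beta A^2\le Q\nu^2$. Hence, by \eqref{ineq1},
\[
2\|Hk\|\|\Pi\|-\tfrac{3\nu}4\|\Pi\|^2\le\tfrac4{3\nu}\|Hk\|^2\le\tfrac{16}3Q(1-h)^2\beta N_0|\p_s\psi|^2\le\tfrac23\beta N_0|\p_s\psi|^2 .
\]
It follows that
\begin{equation}\label{garding}
\|X\|\lesssim\|F\|+|\psi|+\|\sqrt Ny\| .
\end{equation}

\emph{Step 3: the case $a=0$.} The equation for $y$ and \eqref{lin1} give $D_sy=wZ-(\p+3w)^{-1}(wF_1)$. Also $\p y=w(k-\Pi-3y)$. With $\mathsf T=1+\p_s$, we therefore have
\begin{equation}\label{smoothing}
|\mathsf T\psi|+\|\sqrt N\,\mathsf Ty\|\lesssim\|X\|+\|\LL_0^sX\| .
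\end{equation}
Take the Fourier transform in $\tau$, so that $\p_s$ becomes a number $\lambda$ with $\re\lambda=s$. The proofs of \eqref{garding} and \eqref{smoothing} apply to each $\lambda$ separately. Together they give $\|X\|\lesssim\|F\|$ for large $|\lambda|$.

Suppose that this estimate fails for bounded $\lambda$. Then there are $\lambda_i\to\lambda$ and $X_i$ with $\|X_i\|=1$ and $\|F_i\|\to0$. The ODE is regular for finite $x$. So a subsequence converges locally uniformly to a solution of the homogeneous problem, and this limit vanishes by Lemma~\ref{lem:nomode}. Thus $\psi_i\to0$. Also $\|\sqrt Ny_i\|\to0$, since $\|y_i\|$ is bounded, $y_i\to0$ locally uniformly, and $N(-\infty)=0$. This contradicts \eqref{garding}. By Plancherel's theorem, the estimate holds for $a=0$.

\emph{Step 4: general $a$.} The function $X^\flat=\mathsf T^{-1}X$ satisfies
\[
\LL_0^sX^\flat=\mathsf T^{-1}\big(F-(a_1D_s\Pi,a_2D_sZ,0)\big).
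\]
By \eqref{trade}, the right side has norm at most $C(\|F\|+\delta_0\|X\|)$. Apply Step 3 and \eqref{smoothing} to $X^\flat$. This gives $|\psi|+\|\sqrt Ny\|\lesssim\|F\|+\delta_0\|X\|$. We conclude by \eqref{garding}.
\end{proof}

\subsection{Pointwise bounds at the center}
\begin{lemma}\label{lem:sup}
Let $a$ be as in Proposition~\ref{prop:lin}. If $\LL_aX=F$, then $\tn X\lesssim\Xi:=\|X\|_{20}+\tn F$.
\end{lemma}

\begin{proof}
Solving \eqref{lin1} and \eqref{lin2} for the $x$-derivatives gives
\begin{equation}\label{solve}
\p\Pi=NE_1,\qquad \p Z=E_2 .
\end{equation}
Each $E_i$ is a linear combination of $\p_\tau\Pi,\p_\tau Z,\Pi,Z,k,y,F_1,F_2$, with coefficients bounded in $\sn\cdot_3$.

Fix a unit interval $\mathcal I$. In this proof, $|\cdot|_i$ denotes the $H^i(\mathcal I)$ norm at a given $x$. Let $b_0=\frac\nu2+\eta<\nu$. For each $v\in\{\Pi,Z,k,y,F_1,F_2\}$, the function $e^{b_0x}|v|_{20}$ has norm $O(\Xi)$ in $L^2(dx)$. By \eqref{solve} and the Sobolev inequality in $x$, the bound
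\begin{equation}\label{boot}
|\Pi|_3+|Z|_2\lesssim\Xi e^{-bx}
\end{equation}
holds with $b=b_0$.

Assume \eqref{boot} for some $b\in[0,b_0]$. Then $|v|_2\lesssim\Xi e^{-bx}$ for every $v$ as above. Interpolation gives $|v|_4\lesssim|v|_2^{8/9}|v|_{20}^{1/9}$, and so
\[
\int_{x-1}^xN|E_1|_3\,dx'\lesssim\Xi\,e^{(2\eta-b-b_0/9)x}.
\]
By \eqref{exponents}, $b_0/9<\eta$. Integrating the equation for $\Pi$ from $x=0$, we get $|\Pi|_3\lesssim\Xi e^{-b'x}$ with $b'=\max(b-\eta,0)$. Next, \eqref{lin1} reads
\[
(\p+\nu-G)Z=(1+a_1)(NE_1-\p_\tau\Pi)-H(\Pi-k+3y)+F_1 .
\]
We may integrate this from $-\infty$, because $b<\nu$. This gives $|Z|_2\lesssim\Xi e^{-b'x}$.

After finitely many steps, \eqref{boot} holds with $b=0$. The bounds for $\p\Pi$ and $\p Z$ then follow from \eqref{solve}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}
\emph{The a priori bound.} Suppose that $\LL_aX=F$ and $\|X\|_{20}<\infty$. Apply Lemma~\ref{lem:L2} to $\p_\tau^iX$, for $i\le20$, with $\omega=e^{-\delta_0|\tau-\tau_0|}$. Then take the supremum over $\tau_0$. On each unit interval we use Moser's inequality
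\[
\|[\p_\tau^i,a]v\|_{L^2}\lesssim\|\p_\tau a\|_{L^\infty}\|v\|_{H^{19}}+\|a\|_{H^{20}}\|v\|_{L^\infty}.
\]
We take $v=D\Pi$ and $v=\sqrt NDZ$. Their $L^\infty$ norms are at most $C\tn X$. By \eqref{trade} and the product inequality, their norms $\|\cdot\|_{19}$ are at most $C(\tn X+\tn F)$. Hence $\|X\|_{20}\lesssim\tn F+\delta_1\tn X$. Lemma~\ref{lem:sup} shows that $\tn X$ is finite and that $\tn X\lesssim\tn F$.

\emph{Existence.} By this bound and weak compactness, we may mollify $a$ in $\tau$, and we may cut off $F$ to a bounded time interval. We then solve $\LL_a^sX=F$ in the space where $20$ derivatives in $\tau$ have finite unweighted norm. Constants may now depend on $a$.

Let $s$ be large. Drop the terms containing $k$, $y$ and $\mathbf b_0\psi$. Of the boundary conditions, keep only the relation between $\Pi$ and $Z$ obtained by eliminating $\p_s\psi$. On an interval $[-L,0]$, with $Z=0$ at $x=-L$, this is a strictly hyperbolic $2\times2$ system. It has one incoming characteristic and one dissipative boundary condition at each end. It is therefore solvable by the classical theory \cite{BS}. The energy identity of Step 2 above gives
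\[
\sqrt s\,\big(\|\Pi\|+\|\sqrt NZ\|\big)+|(\Pi,Z)(\cdot,0)|\lesssim s^{-1/2}\big(\|F_1\|+\|\sqrt NF_2\|\big)+|F_3| ,
\]
uniformly in $L$. The same estimate holds for the norms with $20$ derivatives in $\tau$. Let $L\to\infty$, and recover $\psi$ and $k_0$ from the remaining boundary conditions. We have $|\psi|\lesssim s^{-1}\|X\|$ and $\|k\|+\|y\|\lesssim\|X\|$. So the dropped terms define an operator of norm $O(s^{-1/2})$, and a Neumann series restores them.

For general $s\ge0$, apply Lemma~\ref{lem:L2} to $\p_\tau^iX$, by induction on $i$. The only top-order commutator is $i\,\p_\tau a\,D_s\p_\tau^{i-1}(\Pi,Z)$, and it is absorbed using \eqref{trade}. This gives an a priori estimate in our space, locally uniformly in $s$. The difference $\LL_a^s-\LL_a^{s'}$ is bounded, with norm $O(|s-s'|)$. The method of continuity therefore gives solvability at $s=0$. \qed

\section{The implosion phase}\label{sec:imp}

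This section carries smooth data up to the collapse time, with the regularity that Theorem~\ref{th:main} requires. The scheme is that of \cite{CSV}: ODEs govern the Taylor coefficients at the origin, and the remainder is transported outward.

\begin{proposition}\label{prop:imp}
Under the hypotheses of Theorem~\ref{th:through}, its conclusions (i) and (ii) hold.
\end{proposition}

\subsection{Self-similar variables}
In this section, let $\tau=-\log(T-t)$, $z=r/(T-t)^c$ and $\Lambda=z\p_z$. Set
\[
\mathbf U=(U_1,U_2,U_3)=\Big(\log\big((T-t)^{3V_0}\rho\big),\ \tfrac{(T-t)u}r,\ \log\big((T-t)^{3V_0+2}\tfrac p{r^2}\big)\Big),\qquad \Theta=e^{U_3-U_1}.
\]
Since $p_{\rm in}(0)=0$, the data for $\mathbf U$ are smooth functions of $z^2$. The Euler equations become
\begin{equation}\label{U}
\begin{aligned}
\p_\tau U_1+(c+U_2)\Lambda U_1+\Lambda U_2&=-3(U_2+V_0),\\
\p_\tau U_2+(c+U_2)\Lambda U_2+\Theta\Lambda U_3&=-U_2-U_2^2-2\Theta,\\
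\p_\tau U_3+(c+U_2)\Lambda U_3+\gamma\Lambda U_2&=-(3\gamma+2)(U_2+V_0).
\end{aligned}
\end{equation}
This system is strictly hyperbolic in $\log z$, with speeds $c+U_2$ and $c+U_2\pm\sqrt{\gamma\Theta}$.

We use the following facts from \cite{CSV}; see also \cite[Section 2]{CCSV}. The ground state is a nonconstant steady solution $\bar{\mathbf U}$, analytic in $z^2$. It satisfies
\[
\bar U_2\ge\bar U_2(0)=-V_0,\qquad \bar\Theta\le\bar\Theta(0)=\Theta_0:=\tfrac32\alpha V_0^2 .
\]
In physical variables it extends smoothly to $\{t=0,\ r>0\}$, with the same trace as the blast wave.

Let $c_b=c-V_0$. By \eqref{clow} below, $c_b>\frac14(2+13\alpha)V_0$, and so $c_b^2>\gamma\Theta_0$. Hence all three speeds of $\bar{\mathbf U}$ are at least $c_b-\sqrt{\gamma\Theta_0}>0$.

\subsection{Proof of Proposition~\ref{prop:imp}}
We fix a large radius $z_1$, specified in Step 3, and then a large integer $k_1$, specified in Step 2. Finally we take $k_*$ large in terms of $k_1$.

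\emph{Step 1: the Taylor coefficients.} By \eqref{U}, the coefficients $\mathbf U_k$ of $z^{2k}$, for $k<k_1$, solve a closed autonomous system of ODEs. Its linearization at the ground state is block triangular. The eigenvalues of the $k$th diagonal block are $\chi-2kc_b$, where $\chi=0$ or
\[
q_k(\chi):=\chi^2+(1-2V_0)\chi-\Theta_0\big(\gamma(2k+2)(2k+3)-2\big)=0 .
\]
Each $q_k$ has one positive and one negative root. We have $q_0(1)=0$, and \eqref{typeI} gives $q_1(2c_b)=0$. It follows that
\[
q_k(2kc_b)=4k(k-1)(c_b^2-\gamma\Theta_0)+(k-1)(6\gamma-2)\Theta_0>0\qquad(k\ge2).
\]
So the spectrum consists of a simple eigenvalue $1$, a double eigenvalue $0$, and negative eigenvalues.

The blocks with $k\ge2$ are invertible. Thus $\bar{\mathbf U}_1\ne0$, since otherwise $\bar{\mathbf U}$ would be constant. The rescalings by $(\mathsf A,\mathsf L)$ therefore form a two-dimensional manifold of equilibria, and it is normally hyperbolic. Its stable manifold is a hypersurface \cite{HPS}.

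The initial point of the ODE depends on $T$. For the unperturbed data, the $k=0$ component of its derivative in $T$ is $(3V_0,-V_0,3V_0+2)$. This is the eigenvector with eigenvalue $1$, so varying $T$ moves the initial point transversally to the hypersurface. By the implicit function theorem, some $T=O(\eps')$ places the initial point on it. We obtain a rescaled profile $\mathbf U^\flat$, with $|\mathsf A-1|+|\mathsf L-1|\lesssim\eps'$, such that
\[
|\mathbf U_k-\mathbf U_k^\flat|+|\p_\tau\mathbf U_k|\lesssim\eps'e^{-\delta\tau}\qquad(k<k_1)
\]
for some $\delta\in(0,1)$.

\emph{Step 2: the remainder.} With a cutoff $\chi_0$ equal to $1$ near $z=0$, write
\[
\mathbf U=\mathbf U^\flat+\chi_0(z)\sum_{k<k_1}(\mathbf U_k-\mathbf U_k^\flat)z^{2k}+\widetilde{\mathbf U}.
\]
The first two terms solve \eqref{U} up to an error $O(\eps'e^{-\delta\tau}z^{2k_1})$, and the same bound holds for the $\Lambda$-derivatives of the error. Initially, $\Lambda^i\widetilde{\mathbf U}=O(\eps'z^{2k_1})$ for $i\le24$ and $z\le z_1$.

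Let $\mathsf S(\mathbf U)$ be a symmetrizer of \eqref{U}, and put
\[
\mathcal E=\sum_{i\le24}\int_0^{z_1}\big\langle\mathsf S\Lambda^i\widetilde{\mathbf U},\Lambda^i\widetilde{\mathbf U}\big\rangle z^{-2k_1}\frac{dz}z .
\]
All speeds are bounded below by some $c_0>0$, so the boundary term at $z_1$ has a favorable sign. As long as $\mathcal E$ is small, the standard energy estimate gives
\[
\p_\tau\mathcal E\le(C_0-2c_0k_1)\mathcal E+C\eps'^2e^{-2\delta\tau}.
\]
Here $C_0$ does not depend on $k_1$, since in each product the weight is placed on one factor. Choose $k_1$ with $2c_0k_1\ge C_0+2$. Then the solution exists on $z\le z_1$ for all later $\tau$, and
\begin{equation}\label{impdecay}
\sum_{i\le23}\sup_{z\le z_1}|\Lambda^i(\mathbf U-\mathbf U^\flat)|\lesssim\eps'e^{-\delta\tau}.
\end{equation}
On a bounded time interval, the same estimate holds with any number of derivatives and any $k_1$, without further smallness. So $\mathbf U$ is a smooth function of $z^2$.

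\emph{Step 3: the trace at $t=T$.} Let $r_0\le1$, and consider the set $\{r_0\le r\le2r_0,\ T-r_0^{1/c}\le t\le T\}$. The characteristic speeds of the ground state are $O(r\min\{(T-t)^{-1},r^{-1/c}\})$. So the domain of dependence of this set at its initial time lies in $\{z_1^{-1}\le z\le z_1\}$, for a number $z_1$ independent of $r_0$. This is our choice of $z_1$.

After rescaling, Lemma~\ref{lem:classical} and \eqref{impdecay} show that the solution extends to this set. Its deviation from the rescaled ground state is $O(\eps'r_0^{\delta/c})$ in the scale-invariant $C^{22}$ norm. For $r_0\gtrsim1$ we apply the lemma from $t=-1$ instead, and obtain a deviation $O(\eps')$. This proves (i) and (ii). \qed

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We use the structure of \eqref{fixed} described in Section~\ref{sec:lag}. Note that $a(X)$ does not involve $Z$, and that every occurrence of $Z$ in $F_1(X)$ carries a factor $N$. The kernel in \eqref{Y} and its $\vartheta$-derivatives are $O(e^{-\nu(x-x')})$, by \eqref{center}. For small $\tn X$, Moser's inequalities in $\tau$ therefore give
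\begin{equation}\label{tame}
\|a(X)\|_{20}+\sn{a(X)}_3+\|\p a(X)\|_{L^\infty}\lesssim\tn X,\qquad \tn{F(X)}\lesssim\eps+\tn X^2 .
\end{equation}
Now let $X,X',X''$ be such that the right side of \eqref{equiv} is at most a small number $\delta$ for each of them. Then, for every admissible $\omega$,
\begin{equation}\label{lip}
\|F(X)-F(X')\|_\omega+\big\|\big((a_1(X)-a_1(X'))D\Pi'',\,(a_2(X)-a_2(X'))DZ'',\,0\big)\big\|_\omega\lesssim\delta\|X-X'\|_\omega .
\end{equation}
These estimates use only past values of $k_0$, so \eqref{lip} also holds on any half-line $\tau\le\tau_2$.

\emph{Existence.} Put $X^0=0$, and solve $\LL_{a(X^i)}X^{i+1}=F(X^i)$ by Proposition~\ref{prop:lin}. By \eqref{tame}, $\tn{X^i}\le C\eps$ for all $i$. By Lemma~\ref{lem:L2} and \eqref{lip}, the sequence is Cauchy in $\|\cdot\|_0$. Its limit $X$ solves \eqref{fixed} and satisfies $\tn X\le C\eps$. It is $C^1$ by \eqref{solve}. By Section~\ref{sec:lag}, it defines a single-shock solution with $\mathrm d\lesssim\eps$.

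The density and the pressure are comparable to those of the blast wave, and $|u|\lesssim r/t$ behind the shock. So the fluxes of mass, momentum and energy through small spheres tend to zero, and the solution is a weak solution across $r=0$. The entropy inequality holds because the only discontinuity is a Lax shock.

The mass and the energy behind the shock are $O(t^\mu)$ and $O(t^\kappa)$. Ahead of it we have the integrable bounds $\rho\lesssim r^{\mu/c-3}$ and $E\lesssim r^{\kappa/c-3}$. Hence the data are attained in $L^1_{loc}$. A dyadic decomposition in $|t|+r^{1/c}$ shows that the fluxes are integrable near the singular point. This proves (i).

\emph{Uniqueness.} Two solutions as in (ii) have the same flow ahead of the shock, by Lemma~\ref{lem:classical}. By \eqref{equiv}, they give small solutions $X,X'$ of \eqref{fixed} on a half-line $\tau\le\tau_1$. Fix $\tau_2<\tau_1$. Let $\widetilde X$ be $X-X'$ multiplied by a cutoff which equals $1$ for $\tau\le\tau_2$ and vanishes near $\tau_1$. Extend $a(X)$ to $\tau>\tau_1$ by reflection.

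For $\tau\le\tau_2$ we estimate $\LL_{a(X)}\widetilde X$ by \eqref{lip}. For $\tau\ge\tau_2$ it is bounded. Lemma~\ref{lem:L2} then gives
\[
\|\widetilde X\|_\omega^2\lesssim\int_{\tau_2}^\infty\omega^2\,d\tau
\]
for every admissible $\omega$ for which the left side is finite. Take $\omega$ proportional to $e^{-s\tau}e^{-\delta_0|\tau-\tau_3|}$, with $\omega(\tau_2)=1$, and let $\tau_3\to-\infty$. Starting from $s=0$, induction shows that the estimate holds for $\omega=e^{-s(\tau-\tau_2)}$ with $s=\delta_0,2\delta_0,\dots$. Letting $s\to\infty$ gives $\widetilde X=0$ for $\tau<\tau_2$. This proves (ii).

\emph{Asymptotics.} The parameters of the rescaled wave in (iii) are $1+O(\eps)$. After decreasing $\eps_*$, we may use (ii) to take this wave as the background. By interpolation, the first three scale-invariant derivatives of $\Dev_0$ also tend to zero. Lemma~\ref{lem:classical} then shows that $d_*(\tau):=\sup_\vartheta|\mathbf d(\tau,\vartheta)|$ tends to zero as $\tau\to-\infty$ (respectively $\tau\to+\infty$). It also gives the convergence of the flow ahead of the shock.

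Let $\omega=e^{-\delta_0|\tau-\tau_0|}$. Since $\|F(X)\|_\omega\lesssim\eps\|X\|_\omega+|d_*|_\omega$, Lemma~\ref{lem:L2} gives $\|X\|_\omega\lesssim|d_*|_\omega$. The right side tends to zero as $\tau_0\to-\infty$ (respectively $\tau_0\to+\infty$). Together with the uniform $C^1$ bound, this shows that $\psi\to0$ and that $\Pi,Z,k,Y\to0$ locally uniformly in $x$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:through}]
Proposition~\ref{prop:imp} gives the solution up to $t=T$. We continue it by Theorem~\ref{th:main}, whose part (iii) gives the asymptotics of the shock. For $t<T$, \eqref{impdecay} and Step 3 of Section~\ref{sec:imp} give $\rho\lesssim r^{\mu/c-3}$ and $E\lesssim r^{\kappa/c-3}$. So $(\rho,\rho\mathbf u,E)$ is continuous in $L^1_{loc}$ from both sides of $t=T$. The same bounds, with an additional logarithm, apply to $\rho\log K$. The two pieces therefore form an entropy solution on $\RR^3\times[-1,\infty)$.
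\end{proof}

\appendix

\section{The inequalities at the shock}\label{app}

We prove \eqref{exponents}, \eqref{ineq1} and \eqref{ineq2}. The proofs of \eqref{exponents} use only the exponents, and the others use \eqref{signs}. Let $\theta_0=\frac\alpha{1+\alpha}$. From \eqref{RHconst},
\[
1-h\le\theta_0\le\theta\le\theta_0+j,\qquad N_0\le\tfrac\alpha\gamma+\big(1-\tfrac\alpha\gamma\big)j ,
\]
where the last bound holds because $N_0$ is convex in $j$.

\subsection{Type I}
\emph{The exponents.} Let $\mathscr R=\sqrt{1+102\alpha+249\alpha^2}$. As observed in \cite{CCSV}, $\mathscr R>1+16\alpha$, since $\alpha<10$. Hence
\begin{equation}\label{clow}
c>\frac{6+13\alpha}{4+12\alpha}>1,\qquad \kappa=5c-2-3V_0>\frac{10+41\alpha}{4+12\alpha}\ge\frac52 .
\end{equation}
Next,
\[
0\le V_\infty=\frac{4(1+2\alpha-\alpha^2)}{\gamma(1+3\alpha)(5+15\alpha+\mathscr R)}\le\frac4{(1+3\alpha)(6+31\alpha)} .
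\]
It follows that $V_\infty<V_0$ and $\alpha V_\infty\le4/(49+2\sqrt{558})\le\frac1{24}$. Therefore
\[
V_\infty\theta_0^2\le\tfrac1{96},\qquad 2\alpha f_\infty\nu\le6\alpha V_\infty\le\tfrac14 .
\]
Also $\mu=\frac{3\gamma}{3\gamma+2}\nu$, so $\frac35\nu\le\mu\le\kappa\le\nu$. This gives \eqref{exponents}.

\emph{Proof of \eqref{ineq1}.} We have $4A(\nu-\mu)\le\frac85\nu\le\nu\kappa$, and $2\alpha f_\infty\le\nu$ is clear. Since $Q\le12V_\infty(1-V_\infty)/(\nu^2\kappa)$, we also get $8Q(1-h)^2\le1/(\nu^2\kappa)\le1$.

From \eqref{gid} and $f\le V$ we get $V\le\frac32V_\infty$. Moreover $0<(c-1)/w\le1$. Hence $P\ge h\kappa$, and
\[
P-h\nu\le3\alpha V_\infty(2+\theta)-6\alpha hV_\infty\le9\theta\alpha V_\infty\le\tfrac38\theta .
\]
In particular $P\le(h+\theta)\nu=(1+j)\nu$.

\emph{Proof of \eqref{ineq2}.} The bounds on $P$ give
\[
S\le2(1-h)\mu\le2\theta_0\nu,\qquad -S\le\nu-\mu+\tfrac38\le\tfrac{11}{20}\nu .
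\]
Consequently
\[
2QS^2\le\tfrac{48}5V_\infty(1-V_\infty)\max\big(4\theta_0^2,\tfrac13\big)\le\tfrac45 .
\]
Since $N_0\le\frac{1+j}2$, the right side of the second inequality in \eqref{ineq2} is at most
\[
\tfrac18(1+j)^3+\tfrac25(1+j)\le\tfrac{21}{40}(1+2j)^2 .
\]
On the other hand, $B\ge\frac\kappa3-\theta_0(c-1)+j(\kappa-c+1)$, and $\kappa-c+1\ge\mu\ge\frac32$. The inequality $V_\infty\ge0$ means that $c-1\le\frac32V_0$. With \eqref{clow}, this gives
\[
\frac\kappa3-\theta_0(c-1)-\frac34\ge\frac{1-3\alpha+14\alpha^2}{12(1+\alpha)(1+3\alpha)}>0 .
\]
Thus $B\ge\frac34(1+2j)$, and \eqref{ineq2} follows from $\frac9{16}>\frac{21}{40}$.

\subsection{Type II}
\emph{The exponents.} Here $\alpha\le\frac12$ and $2\gamma/\Sigma^2\le\frac12$. So $\frac23\le c<1$, $\mu=3c$, and $\kappa=5c-2\ge2c\ge\frac43$. Let $e_*=3V_\infty=2(1-c)/\gamma$. Then
\[
0<e_*\le4c/\Sigma^2\le0.69\,c,\qquad \nu=3c-e_*\ge2.31\,c,\qquad f_\infty\le e_*/\nu\le0.3 .
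\]
Thus $\nu<\mu<\frac43\nu$, and \eqref{exponents} follows.

\emph{Proof of \eqref{ineq1}.} The first two inequalities are now clear. The third follows from $Q\le0.45/\kappa^2<0.26$ and $1-h\le\frac13$.

By \eqref{VII}, $(1-c)/w\le2\sqrt\gamma/\Sigma\le1$. Hence $h\kappa\le P\le h\nu+4\alpha V$. Also
\[
4(1+\alpha)V\le2\sqrt2(\gamma+1)c/\Sigma\le3c .
\]
For the last step, note that $2\sqrt2(\gamma+1)-3\Sigma$ is convex in $\gamma$, and is nonpositive at $\gamma=1$ and $\gamma=2$. Using $\kappa=\nu-6\alpha V_\infty$ and $h\ge\frac1{1+\alpha}$, we obtain
\[
P-h\nu\le4\alpha V-6\alpha hV_\infty\le\theta_0(3c-6V_\infty)\le\theta\nu .
\]
Thus $P\le(1+j)\nu$.

\emph{Proof of \eqref{ineq2}.} Since $h\ge\frac23$, we have $S\le4c-\frac23\kappa\le\frac83c$. Also $-S\le P-\mu\le4\alpha V\le2c$. Hence
\[
S^2/\nu^2\le\big(\tfrac{8}{3\cdot2.31}\big)^2\le\tfrac43\le\kappa .
\]
We have $\beta\ge\frac34(1-j)$. For $j\le\frac23$ this gives $A\le0.4/(1-j)\le0.4(1+3j)$. For $j\ge\frac23$ we use $A\le\frac32$. In both cases $A\le\frac12(1+3j)$, and so $2QS^2\le(1+3j)e_*$.

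Furthermore $N_0\le\frac14(1+3j)$, $(1+j)^2\le1+3j$ and $f_\infty\nu\le e_*$. So the right side of the second inequality in \eqref{ineq2} is at most
\[
\tfrac14\gamma e_*(1+3j)^2=\tfrac12(1-c)(1+3j)^2\le\tfrac16(1+3j)^2 .
\]
Finally,
\[
B-\kappa(\tfrac13+j)=2\gamma(V-V_\infty)+\theta(1-c)\big(1-\tfrac{\gamma V}{c-V}\big).
\]
The right side is nondecreasing in $V$ on the range of the profile, by \eqref{VII}. It is nonnegative at $V=V_\infty$, since $\gamma V_\infty\le\frac c3\le\frac\nu3$. Thus $B\ge\frac49(1+3j)$, and \eqref{ineq2} follows from $\frac{16}{81}>\frac16$.

\begin{thebibliography}{99}
\bibitem{Ali} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989).
\bibitem{BS} S. Benzoni-Gavage and D. Serre, \emph{Multidimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.
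\bibitem{BDSV} T. Buckmaster, T. Drivas, S. Shkoller and V. Vicol, Simultaneous development of shocks and cusps for 2D Euler with azimuthal symmetry from smooth data, \emph{Ann. PDE} 8 (2022).
\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller and V. Vicol, A new class of Euler explosions, arXiv:2606.18152.
\bibitem{CSV} J. Chen, S. Shkoller and V. Vicol, Smooth and stable Euler implosions, arXiv:2605.00808.
\bibitem{CL} D. Christodoulou and A. Lisibach, Shock development in spherical symmetry, \emph{Ann. PDE} 2 (2016).
\bibitem{Ci} G. Cialdea, Nonlinear stability of the Guderley imploding shock wave in radial symmetry, arXiv:2610.01690.
\bibitem{CRS} S. Cicortas, I. Rodnianski and E. Sandine, Instability of self-similar implosions for the compressible Euler equations, arXiv:2611.07762.
\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for moving-boundary 1-D compressible Euler equations in physical vacuum, \emph{Comm. Pure Appl. Math.} 64 (2011).
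\bibitem{Gud} G. Guderley, Starke kugelige und zylindrische Verdichtungsst\"osse in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse, \emph{Luftfahrtforschung} 19 (1942).
\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{HVMC} C. Huete, A. Velikovich, D. Mart\'inez-Ruiz and A. Calvo-Rivera, Stability of expanding accretion shocks for an arbitrary equation of state, \emph{J. Fluid Mech.} 927 (2021).
\bibitem{JLS1} J. Jang, J. Liu and M. Schrecker, On self-similar converging shock waves, arXiv:2310.18483.
\bibitem{JLS2} J. Jang, J. Liu and M. Schrecker, Converging/diverging self-similar shock waves: from collapse to reflection, arXiv:2403.12247.
\bibitem{Laz} R. Lazarus, Self-similar solutions for converging shocks and collapsing cavities, \emph{SIAM J. Numer. Anal.} 18 (1981).
\bibitem{Maj} A. Majda, The stability of multidimensional shock fronts, \emph{Mem. Amer. Math. Soc.} 275 (1983).
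\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid I, II, \emph{Ann. of Math.} 196 (2022).
\end{thebibliography}

\end{document}
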